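\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fz}{\mathfrak z}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The Sen vector field of a rigid analytic space}
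\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the descent problem along $\mathbb C_p/\Q_p$ for separated rigid analytic spaces. A continuous semilinear Galois action on such a space has a Sen vector field, which vanishes exactly when the space descends. For pro-\'etale families of smooth spaces over a smooth base, the obstruction is a nonlinear Higgs field. This extends theorems of Sen on vector spaces and of Heuer on torsors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a complete discretely valued extension $K$ of $\Q_p$ with perfect residue field. Let $C$ be the completion of an algebraic closure of $K$, and $G_K$ the absolute Galois group. Tate \cite{Tate} proved that $C^{G_K}=K$, but also that $C(1)$ has no nonzero invariants, so that Galois descent along $C/K$ fails. Sen \cite{Sen} found the exact obstruction. A finite-dimensional continuous semilinear representation of $G_K$ over $C$ carries a canonical operator, which determines the representation and vanishes if and only if it comes from $K$.

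When $K$ is replaced by a smooth rigid space $X$ over $C$, the corresponding question is whether a pro-\'etale vector bundle is analytic. The obstruction is then a Higgs field, and this is the local part of the $p$-adic Simpson correspondence \cite{Fal,AGT,LZ}; see \cite{ALRS,Bhatt} for recent approaches. Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC} extended the theory to a class of Banach modules. Heuer \cite{HeuT,HeuM} extended it to torsors under any rigid analytic group.

Less is known about descent of the spaces themselves. Conrad and Temkin showed that finite Galois descent is effective for separated spaces \cite{CT09}, and that many properties of spaces and morphisms descend along arbitrary field extensions \cite{CT19}. To our knowledge, it has remained open which rigid spaces with a Galois action descend from $C$ to $K$, and which pro-\'etale families of smooth spaces are rigid spaces. The theory of torsors does not answer this. The automorphism group of a closed disc is already infinite-dimensional, a singular space is not given with any model over a finite extension, and the fibres of a family may vary.

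In this work we answer both questions for separated spaces.

\subsection*{The Sen vector field}
Call a semilinear action of $G_K$ on a rigid space $Y$ over $C$ \emph{continuous} if $Y$ is covered by affinoids $U$, each stable under an open subgroup whose orbit maps on $\cO(U)$ are continuous. We do not assume that $Y$ is smooth, proper or reduced. Let $\chi_{\mathrm{cyc}}$ be the cyclotomic character.

\begin{maintheorem}[Theorems \ref{thm:equiv}, \ref{thm:descent} and \ref{thm:complete}]\label{A}
Let $Y$ be a separated rigid space over $C$ with a continuous semilinear action of $G_K$. It carries a $G_K$-invariant vector field $\Theta_Y$, functorial in $Y$ and unchanged by finite extension of $K$, with the following properties.
\begin{enumerate}
\item The space $Y$, with its action, is the base change of a rigid space over $K$ if and only if $\Theta_Y=0$.
\item If $Y$ is quasi-compact, then $(Y,\Theta_Y)$ is the base change of a pair $(Z,\theta)$ over a finite extension $L$ of $K$, in such a way that $g\in G_L$ acts on functions by
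\[ \exp\big(\log\chi_{\mathrm{cyc}}(g)\,\theta\big)\otimes g. \]
Every quasi-compact separated $Z$ with a vector field arises in this way, after enlarging $L$.
\item Two quasi-compact such spaces $Y,Y'$ are $G_L$-equivariantly isomorphic for some finite $L/K$ if and only if $(Y,\Theta_Y)\cong(Y',\Theta_{Y'})$ over $C$.
\end{enumerate}
\end{maintheorem}

If $Y$ is the affine space whose linear functions form a semilinear representation $V$, then $\Theta_Y$ is the derivation extending the Sen operator of $V$.

\subsection*{The Higgs field of a pro-\'etale family}
Let $X$ be a smooth rigid space. A \emph{pro-\'etale family} over $X$ is a separated morphism of diamonds $\pi\colon Y\to X$ which becomes a smooth morphism of adic spaces over each member of some pro-\'etale cover of $X$ by affinoid perfectoid spaces. Examples include pro-\'etale vector bundles and torsors under separated smooth groups over $X$.

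\begin{maintheorem}[Theorem \ref{thm:higgs}]\label{B}
Let $X$ be a smooth rigid space over $C$. Every pro-\'etale family $\pi\colon Y\to X$ has a canonical Higgs field
\[ \theta_Y\in H^0\big(Y,T_{Y/X}\otimes\pi^*\Omega^1_X(-1)\big),\qquad [\theta_Y,\theta_Y]=0, \]
functorial in $Y$ and compatible with base change in $X$.
\begin{enumerate}
\item The diamond $Y$ is a smooth rigid space over $X$ if and only if $\theta_Y=0$.
\item If $\pi$ is quasi-compact, then \'etale locally on $X$ the family is the twist of a quasi-compact separated smooth $Z\to X$ by the flow of a Higgs field $\theta$ on $Z$. Every pair $(Z,\theta)$ occurs \'etale locally, and two families are \'etale locally isomorphic if and only if their pairs are.
\end{enumerate}
\end{maintheorem}

For torsors under a rigid group over $C$, the counterpart of this theorem is Heuer's sheafified correspondence \cite{HeuM}.

\subsection*{A nonlinear Simpson correspondence}
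Theorem \ref{B} globalizes when the Higgs field comes from a group action. Let $J$ be a commutative separated smooth group over $X$, and $\cL$ a pro-\'etale $J$-torsor. Its Higgs field is given by a section $\tau$ of $\Lie J\otimes\Omega^1_X(-1)$. If $J$ acts on a family $Y$, the infinitesimal action sends $\tau$ to a Higgs field $\tau_Y$ on $Y$.

\begin{maintheorem}[Theorem \ref{thm:twist}]\label{C}
The functor $Z\mapsto\cL\times^JZ$ is an equivalence from separated smooth rigid $X$-spaces with a $J$-action to pro-\'etale families $Y$ with a $J$-action such that $\theta_Y=\tau_Y$.
\end{maintheorem}

Twisting by a torsor is the mechanism behind the linear correspondences of \cite{AGT,HeuS}, and we take the idea from there.

\subsection*{Further questions}
Theorem \ref{C} requires the group $J$ and the torsor $\cL$; we do not obtain a global correspondence for all Higgs fields. We also leave open the case of singular fibres in Theorem \ref{B}, and the analogue of Theorem \ref{A} over $B_{\mathrm{dR}}^+$.

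\subsection*{Proofs of Theorems A and B}
We treat the two theorems together. An affinoid algebra has finitely many topological generators, and a small open subgroup moves them very little. It therefore moves all monomials very little, uniformly in the degree. Over $C$, some of these monomials form an orthonormal basis, even for a singular algebra. So the action is given by a cocycle which is continuous for the operator norm.

This is enough to run the method of Tate and Sen, as axiomatized in \cite{BC}. The resulting linear theory is a variant of that of \cite{Pan,RC}, and we include proofs because we need it for modules without a basis. It produces a submodule at finite level which is unique up to extension of scalars. By uniqueness, it is a subalgebra and the Sen operators are derivations. We show that this subalgebra is affinoid and compatible with rational localization, and then glue. Part (3) of Theorem \ref{A} needs a second, non-abelian approximation in the centralizer of $\Theta_Y$.

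\smallskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:linear} contains the linear theory, and Section \ref{sec:spaces} applies it to spaces. Section \ref{sec:sen} completes the proof of Theorem \ref{A}. Section \ref{sec:higgs} proves Theorems \ref{B} and \ref{C}. In Section \ref{sec:app} we deduce that descent is automatic in the absence of vector fields.

\smallskip
\noindent\textbf{Notation.}
\begin{enumerate}
\item We normalize $|p|=p^{-1}$. Norms are ultrametric, and completed tensor products carry the tensor product norm.
\item Rigid spaces are viewed as adic spaces. A \emph{vector field} on a space over a base is a continuous derivation of the structure sheaf, linear over the base.
\item A \emph{standard \'etale} map of affinoids is a finite composite of rational embeddings and finite \'etale maps. A smooth morphism is locally standard \'etale over a relative closed ball.
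\item Groups act on functions on the left. In computations we fix an isomorphism $\Z_p(1)\cong\Z_p$.
\end{enumerate}

\section{Preliminaries on perfectoid towers}\label{sec:prelim}

\subsection{The two situations}
Until the end of Section \ref{sec:spaces}, we work with an affinoid $X=\Spa(R,R^\circ)$, a cover $\tX\to X$ with profinite Galois group $G$, and a homomorphism $\chi=(\chi_1,\dots,\chi_e)\colon G\to\Z_p^e$, of one of the following kinds.
\begin{enumerate}
\item[(I)] $R=K$, $\tX=\Spa(C,\cO_C)$, $G=G_K$, $e=1$ and $\chi=\log\chi_{\mathrm{cyc}}$.
\item[(II)] $X$ is connected, with a standard \'etale map $(T_1,\dots,T_e)$ to the $e$-dimensional affinoid torus over $C$. The cover $\tX$ is the universal pro-finite-\'etale cover, and $\chi_i$ is the Kummer character of $T_i$.
\end{enumerate}
In both cases $\tX=\Spa(\Lambda,\Lambda^\circ)$ is affinoid perfectoid. We give $\Lambda$ and its subrings the spectral norm. For $G'\subseteq G$ open, the ring $R_{G'}=\Lambda^{G'}$ is finite \'etale over $R$, and the union of these rings is dense in $\Lambda$. By \emph{shrinking $G$} we mean replacing $(G,R)$ by $(G',R_{G'})$. This preserves both situations.

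In situation (II), by \cite[Proposition 3.23, Lemma 3.24]{SchS}, there is an $R$-linear isomorphism
\begin{equation}\label{eq:HT}
H^1_{\mathrm{cont}}(G,\Lambda)\cong\Omega^1(X)
\end{equation}
sending the Kummer character of a unit $u$ to $\dlog u$. In particular, the $\chi_i$ are linearly independent. Thus $\chi(G)$ is open in both situations.

Set $H=\ker\chi$, $R_\infty=\Lambda^H$, $G_n=\chi^{-1}(p^n\Z_p^e)$ and $R_n=\Lambda^{G_n}$. For large $n$, let $\sigma_i\in G_n/H$ be the element whose image under $\chi$ is $p^n$ times the $i$-th basis vector. We use two standard facts.
\begin{enumerate}
\item[(T1)] For every open normal $H_1\subseteq H$ there is $\alpha\in\Lambda^{H_1}$ with $\|\alpha\|\le p$ and $\sum_{s\in H/H_1}s(\alpha)=1$.
\item[(T2)] There is $\kappa\ge1$ such that, for all large $n$, there are commuting $R_n$-linear $G_n$-equivariant projectors $P_1,\dots,P_e$ on $R_\infty$ with the following properties. Their product has image $R_n$. The operator $\sigma_i-1$ is zero on the image of $P_i$ and invertible on its kernel. Both $P_i$ and $(\sigma_i-1)^{-1}(1-P_i)$ have norm at most $\kappa$.
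\end{enumerate}
Fact (T1) is almost purity for the perfectoid ring $R_\infty$. In situation (I), fact (T2) is Tate's theorem on normalized traces \cite[\S3.1]{Tate}; see also \cite[\S4.1]{BC}.

In situation (II), fix a large $m$. By \cite[Example 4.4, Lemma 4.5]{SchR}, the ring $R_\infty$ is the completed direct sum of the modules $R_mT^a$, for $a\in(\Z[1/p]\cap[0,p^{-m}))^e$, and its norm is equivalent to the supremum norm. Let $P_i$ retain the terms with $p^na_i\in\Z$. On any other term, $\sigma_i$ acts by a $p$-power root of unity $\zeta\ne1$, and $|\zeta-1|\ge p^{-1}$. This gives (T2).

\subsection{Invariants}

\begin{lemma}\label{lem:inv}
Let $D$ be a Banach $R$-module, and let $G$ act on $D\hot_R\Lambda$ through $\Lambda$.
\begin{enumerate}
\item We have topological isomorphisms $D\hot_RR_\infty\cong(D\hot_R\Lambda)^H$ and $D\cong(D\hot_R\Lambda)^G$.
\item A bounded map $\varphi\colon E\to D$ of Banach $R$-modules is surjective if $\varphi\hot\Lambda$ is.
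\end{enumerate}
\end{lemma}

\begin{proof}
The filtered union of the rings $\Lambda^{H_1}$ is dense in $\Lambda$. So the norm over $\Lambda$ of a tensor with coefficients in this union is the infimum of its norms over the rings $\Lambda^{H_1}$. Given $H_1$, choose $\alpha$ as in (T1) and coset representatives $s$, and put $r(v)=\sum_ss(\alpha v)$. This operator has norm at most $p$, fixes the $H$-invariants, and retracts $\Lambda^{H_1}$ onto $R_\infty$.

(1) The retractions show that $D\hot R_\infty\to D\hot\Lambda$ is a closed embedding. If an invariant $v$ is close to $v_1\in D\otimes\Lambda^{H_1}$, then it is close to $r(v_1)\in D\otimes R_\infty$. This proves the first isomorphism. By (T2), the $G_n$-invariants are $D\otimes_RR_n$, and finite Galois descent gives the second.

(2) Composing $r$ with a bounded retraction $R_\infty\to R_n\to R$, we get $R$-linear retractions $\Lambda^{H_1}\to R$ whose norms are bounded by a constant $c$. By the open mapping theorem there is $c'$ with the following property. For $d\in D$ we can find $H_1$ and $v\in E\otimes\Lambda^{H_1}$ with $\|v\|\le c'\|d\|$ and $\|d-\varphi(v)\|\le\|d\|/2c$, the norms being taken over $\Lambda^{H_1}$. Retracting $v$ gives $v'\in E$ with $\|v'\|\le cc'\|d\|$ and $\|d-\varphi(v')\|\le\|d\|/2$. We conclude by successive approximation.
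\end{proof}

\begin{lemma}\label{lem:ax}
Let $G$ act semilinearly and isometrically on a Banach $\Lambda$-module $M$. Let $v\in M$ have continuous orbit map, and set $\delta=\sup_{h\in H}\|hv-v\|$. Then there is $v'\in M^H$ with continuous orbit map and $\|v'-v\|\le p\delta$.
\end{lemma}

\begin{proof}
Assume $\delta>0$. Choose an open normal $H_1\subseteq H$ moving $v$ by at most $\delta/2p$, and put $v_1=\sum_ss(\alpha v)$ as above. Then $v_1$ has continuous orbit map, $\|v_1-v\|\le p\delta$, and $\|hv_1-v_1\|\le\delta/2$ for $h\in H$. Iterating gives a Cauchy sequence. Its orbit maps converge uniformly, so its limit has the required properties.
\end{proof}

\subsection{A spectral gap}

\begin{lemma}\label{lem:gap}
Let $N$ be a Banach $R_n$-module, $P$ a projector on $N$ of norm at most $\kappa$, and $\sigma^0$ a bounded operator commuting with $P$. Assume that $\sigma^0-1$ vanishes on $PN$ and has an inverse of norm at most $\kappa$ on $(1-P)N$. Let $\sigma$ be an operator with $\|\sigma-\sigma^0\|\le\varepsilon<\kappa^{-2}$. Then
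\[ N'=\{v\in N:\kappa^k\|(\sigma-1)^kv\|\to0\} \]
is the graph of a linear map $u\colon PN\to(1-P)N$ of norm at most $\kappa^2\varepsilon$. On $N'$ we have $\|\sigma-1\|\le\kappa\varepsilon$.
\end{lemma}

\begin{proof}
Write $\sigma-1=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ on $PN\oplus(1-P)N$. Then $a,b,c$ have norm at most $\kappa\varepsilon$, and $d$ has an inverse of norm at most $\kappa$. The graph of $u$ is $\sigma$-stable if and only if
\[ u=d^{-1}(ua+ubu-c). \]
The right hand side is a contraction of the unit ball, with values of norm at most $\kappa^2\varepsilon<1$. Let $u$ be its fixed point. The isometry $x\mapsto x+ux$ identifies $\sigma-1$ on the graph with $a+bu$, which has norm at most $\kappa\varepsilon$. So the graph lies in $N'$.

Conversely, the graph is the kernel of $q(x,y)=y-ux$, and $q\circ(\sigma-1)=(d-ub)\circ q$. Since $d-ub$ has an inverse of norm at most $\kappa$, we get $\|q(v)\|\le\kappa^k\|q((\sigma-1)^kv)\|$ for all $k$. Hence $q$ vanishes on $N'$.
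\end{proof}

\subsection{Quotients and diamonds}
We use the following case of \cite[Theorem 1.2.2]{CT09}.

\begin{theorem}[Conrad--Temkin]\label{thm:CT}
If a finite group $\Delta$ acts freely on a quasi-compact separated rigid space $Z$, then $Z/\Delta$ is a separated rigid space and $Z\to Z/\Delta$ is a finite \'etale $\Delta$-torsor.
\end{theorem}

Quasi-compactness can be dropped, by covering $Z$ with $\Delta$-stable quasi-compact open subsets.

We also use that the passage to diamonds is fully faithful on smooth rigid spaces \cite[Proposition 10.2.3]{SW}, and more generally on spaces smooth over a perfectoid space over $C$ \cite[\S2]{HeuM}. In particular, on such spaces a vector bundle has the same sections in the analytic topology and in the v-topology.

\section{Sen models of Banach modules}\label{sec:linear}

A \emph{representation} will be a Banach $\Lambda$-module $M$ on which $G$ acts by bounded semilinear operators, with continuous orbit maps.

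\begin{definition}
We call $M$ \emph{norm-continuous} if, after shrinking $G$, there are a Banach $R$-module $M_0$ and a map $\iota\colon M_0\to M$ inducing $M_0\hot_R\Lambda\cong M$, such that $g\mapsto g\circ\iota$ is continuous for the operator norm.
\end{definition}

\begin{definition}
A \emph{Sen model} of $M$ is a closed $R$-submodule $D$ with $D\hot_R\Lambda\cong M$, together with commuting bounded $R$-linear operators $\theta_1,\dots,\theta_e$ on $D$, such that
\[ g|_D=\exp(\chi(g)\cdot\theta),\qquad\text{where }\chi(g)\cdot\theta=\textstyle\sum_i\chi_i(g)\theta_i. \]
We require that $\|\chi(g)\cdot\theta\|\le p^{-2}$ for all $g\in G$, for some norm defining the topology of $D$.
\end{definition}

When we shrink $G$ to $G'$, we replace $D$ by the Sen model $D\otimes_RR_{G'}$.

\begin{proposition}\label{prop:exist}
A norm-continuous representation has a Sen model for some open $G'\subseteq G$, which is isomorphic to $M_0\otimes_RR_{G'}$ as a Banach module.
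\end{proposition}

\begin{proof}
Give $M=M_0\hot\Lambda$ the tensor product norm, and write $g^0=1\otimes g$. Then $\|g-g^0\|\le\|g\iota-\iota\|$. After shrinking $G$, the right hand side is at most $p^{-2}$, so $G$ acts isometrically. Lemma \ref{lem:ax}, applied to $\iota\in\Hom_R(M_0,M)$, gives an $H$-invariant $\iota'$ with continuous orbit map and $\|\iota'-\iota\|<1$. Its $\Lambda$-linear extension is again an isomorphism. So we may assume that $\iota$ is $H$-invariant.

By Lemma \ref{lem:inv}, the module $N=M^H$ equals $M_0\hot R_\infty$. The operators in (T2) extend to $N$ with the same bounds. Given $\varepsilon>0$, we have $\|\sigma_i-\sigma_i^0\|\le\varepsilon$ on $N$ for large $n$, while $\kappa$ does not depend on $n$.

Apply Lemma \ref{lem:gap} to $\sigma_1$. By its definition, $N'$ is stable under all the $\sigma_i$. Transport them to $P_1N$ along the isomorphism $P_1\colon N'\to P_1N$. Since $P_1$ commutes with $\sigma_i^0$, the transported operators are within $\kappa\varepsilon$ of the $\sigma_i^0$. We can therefore apply the lemma to $\sigma_2$ on $P_1N$, and so on.

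After $e$ steps we obtain an $R_n$-linear closed embedding $j\colon M_0\otimes_RR_n\to N$, whose image $D$ is stable under the $\sigma_i$. Both $\|j|_{M_0}-\iota\|$ and the norms of the $\sigma_i-1$ on $D$ tend to $0$ with $\varepsilon$. For small $\varepsilon$, it follows that $D\hot_{R_n}\Lambda\cong M$. Then $D$, with $\theta_i=p^{-n}\log\sigma_i$, is a Sen model for $G_n$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $(D,\theta)$ and $(D',\theta')$ be Sen models of $M$ and $M'$, and let $f\colon M\to M'$ be bounded, $\Lambda$-linear and equivariant. After shrinking $G$, we have $f(D)\subseteq D'$ and $f\theta_i=\theta_i'f$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:inv}, $f(D)$ lies in $D'\hot R_\infty$. Take $n$ so large that all $p^n\theta_i$ and $p^n\theta_i'$ have norm less than $\kappa^{-1}$ and at most $p^{-2}$. On $D'\hot R_\infty$, the element $\sigma_i$ acts by $\exp(p^n\theta_i')\otimes\sigma_i$. It commutes with $P_i$, and $\sigma_i-1$ has an inverse of norm at most $\kappa$ on $\ker P_i$. For $v\in D$ we have $\kappa^k\|(\sigma_i-1)^kf(v)\|\to0$. Hence $(1-P_i)f(v)=0$ for all $i$, that is, $f(v)\in D'\otimes_RR_n$. Since $f$ commutes with $\sigma_i$, it commutes with $\log\sigma_i$.
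\end{proof}

Taking $f$ to be the identity, we see that any two Sen models agree after shrinking $G$. So the $\Lambda$-linear extensions of the $\theta_i$ to $M$ depend only on $M$ and $\chi$. We now describe their dependence on $\chi$.

\begin{proposition}\label{prop:change}
In situation (II), let $u_1,\dots,u_r\in R^\times$ have Kummer characters $\chi'_1,\dots,\chi'_r$. Suppose that $M=D'\hot_R\Lambda$ and that $g|_{D'}=\exp(\chi'(g)\cdot\theta')$ for commuting bounded operators $\theta'_1,\dots,\theta_r'$ on $D'$. After shrinking $G$, the representation $M$ has a Sen model, and on $M$ we have
\[ \textstyle\sum_i\theta_i\otimes\dlog T_i=\sum_j\theta_j'\otimes\dlog u_j. \]
\end{proposition}

\begin{proof}
Write $\dlog u_j=\sum_ia_{ji}\dlog T_i$ with $a_{ji}\in R$. By \eqref{eq:HT} there are $z_j\in\Lambda$ with
\[ g(z_j)-z_j=\chi'_j(g)-\textstyle\sum_ia_{ji}\chi_i(g). \]
If we subtract from $z_j$ an element of $R_{G'}$, this identity persists for $g\in G'$. So after shrinking $G$ we may take the $z_j$ small enough that $\Phi=\exp(-\sum_jz_j\theta'_j)$ is an automorphism of $M$. Put $\theta_i=\sum_ja_{ji}\theta'_j$. For $v\in D'$,
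\[ g(\Phi v)=\exp\big({\textstyle\sum_j}(\chi'_j(g)-g(z_j))\theta'_j\big)v=\exp(\chi(g)\cdot\theta)\,\Phi v. \]
Thus $(\Phi D',\theta)$ is a Sen model after shrinking $G$ once more.
\end{proof}

\section{Sen models of spaces}\label{sec:spaces}

\subsection{Continuous actions}
A \emph{space over $\tX$} will be a separated rigid space over $C$ in situation (I), and a separated smooth adic space over $\tX$ in situation (II). Let $Y$ be such a space, with a semilinear action of $G$.

\begin{definition}
An affinoid open $U\subseteq Y$ is \emph{good} if it is stable under an open subgroup whose orbit maps on $\cO(U)$ are continuous. In situation (II) we also require $U$ to be standard \'etale over a ball over $\tX$. The action is \emph{continuous} if good affinoids cover $Y$.
\end{definition}

\begin{lemma}\label{lem:good}
If $U$ is good, then so are its rational subsets, and $\cO(U)$ is norm-continuous.
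\end{lemma}

\begin{proof}
Let $\Lambda\langle X_1,\dots,X_m\rangle\to A=\cO(U)$ be a surjection sending $X_k$ to $x_k$, and give $A$ the residue norm. If $g$ preserves $U$ and moves each $x_k$ by at most $\varepsilon\le1$, then
\begin{equation}\label{eq:gen}
\|g(F(x))-F^g(x)\|\le\varepsilon\|F\|
\end{equation}
for every power series $F$, where $F^g$ is obtained by acting on the coefficients. So all orbit maps are continuous as soon as those of the generators are.

A rational subset $\{|f_j|\le|h|\}$ is unchanged by small perturbations of $f_j$ and $h$, so it has open stabilizer. Its ring is topologically generated by the $x_k$ and the $f_j/h$, whose orbit maps are continuous. This proves the first claim.

In situation (II), after shrinking $G$, we have $U=W\times_X\tX$ with $W$ standard \'etale over a ball over $X$. Indeed, rational subsets descend to finite level by approximation, and finite \'etale covers descend by \cite[Proposition 11.23, Lemma 15.6]{SchD}. Take $M_0=\cO(W)$, and take the $x_k$ to be generators of $M_0$ over $R$. Then \eqref{eq:gen}, for $F$ with coefficients in $R$, gives norm-continuity.

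In situation (I), let $A_0\subseteq A$ be the image of $\cO_C\langle X_1,\dots,X_m\rangle$. It is flat over $\cO_C$, hence topologically of finite presentation \cite[Proposition 1.1]{BL}. Now $\cO_C/p$ is the union of the Artinian local rings $\cO_L/p$, for $L/K$ finite. By \cite[11.2.6]{EGA}, the algebra $A_0/p$ is the base change of a flat quotient $B$ of some $(\cO_L/p)[X_1,\dots,X_m]$. Choose monomials which form a basis of $B$ modulo the maximal ideal of $\cO_L$. By flatness they form a basis of $B$, hence of $A_0/p$, and hence an orthonormal basis of $A$. Let $M_0$ be their closed $K$-span. Then $A=M_0\hot_KC$, and \eqref{eq:gen} again gives norm-continuity.
\end{proof}

\subsection{The affinoid case}

\begin{proposition}\label{prop:affinoid}
Let $U$ be good. After shrinking $G$, the representation $\cO(U)$ has a Sen model $(D,\theta)$ with the following properties.
\begin{enumerate}
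\item $D$ is an affinoid $R$-subalgebra, and the $\theta_i$ are derivations.
\item The affinoid $Z=\Spa(D,D^\circ)$ satisfies $Z\times_X\tX=U$. In situation (II), it is smooth over $X$.
\item Let $V\subseteq U$ be rational. After shrinking $G$ further, $V$ is the preimage of a rational subset $Z_V\subseteq Z$, and $\cO(Z_V)$ with the derivations induced by the $\theta_i$ is a Sen model of $\cO(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $A=\cO(U)$, and take $D$ from Proposition \ref{prop:exist}. The module $D\hot_RD$, with the operators $\theta_i\otimes1+1\otimes\theta_i$, is a Sen model of $A\hot_\Lambda A$, and $(R,0)$ is a Sen model of $\Lambda$. Apply Proposition \ref{prop:unique} to the multiplication and the unit of $A$. After shrinking $G$, we find that $D$ is a subalgebra and the $\theta_i$ are derivations.

Take generators $x_k$ as in the proof of Lemma \ref{lem:good}. Any small enough perturbation of them still defines a surjection $\Lambda\langle X_1,\dots,X_m\rangle\to A$. The union of the rings $D\otimes_RR_{G'}$ is dense in $A$, so after shrinking $G$ we may assume that $x_k\in D$. Then $R\langle X_1,\dots,X_m\rangle\to D$ is surjective by Lemma \ref{lem:inv}(2).

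(2) Both spaces have ring of functions $A$. For both, the ring of integral elements is the smallest one containing $\Lambda^\circ$ and the $x_k$, and this ring is unchanged by the perturbation. So the spaces agree.

In situation (II), the $R$-module $D$ is isomorphic to $\cO(W)$ by Proposition \ref{prop:exist}, so it is flat. Each $C$-point of $X$ lifts to $\tX$, so the fibre of $Z$ over it is a fibre of $U$ and is smooth. Hence $Z\to X$ is smooth.

(3) Write $V=\{|f_j|\le|h|\}$, where one of the $f_j$ is a power of $p$. By density we may take $f_j,h\in D$ after shrinking $G$. This defines $Z_V$. We have $\cO(Z_V)\hot_R\Lambda=\cO(V)$, and $\cO(Z_V)$ is closed in $\cO(V)$ by Lemma \ref{lem:inv}. The $\theta_i$ extend to commuting bounded derivations of $\cO(Z_V)$. For $g$ near $1$, the maps $g$ and $\exp(\chi(g)\cdot\theta)$ are continuous ring homomorphisms $\cO(Z_V)\to\cO(V)$. They agree on $D$, so they are equal.
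\end{proof}

Suppose that the action on $Y$ is continuous. The intersection of two good affinoids is covered by subsets which are rational in both. By Propositions \ref{prop:unique} and \ref{prop:affinoid}, the $\theta_i$ therefore glue to commuting vector fields $\theta_{Y,1},\dots,\theta_{Y,e}$ on $Y$ over $\tX$.

By Proposition \ref{prop:unique}, these vector fields are compatible with equivariant morphisms, and they are unchanged by shrinking $G$. They are $G$-invariant: since $\chi$ is invariant under conjugation, an element of $G$ carries a Sen model of a good affinoid to a Sen model of its translate.

\subsection{Gluing}
Let $Z$ be a quasi-compact separated rigid space over $X$, smooth in situation (II), with commuting vector fields $\theta_1,\dots,\theta_e$ over $X$. Cover $Z$ by finitely many affinoids $Z_a$, standard \'etale over balls in situation (II). Cover each $Z_a\cap Z_b$ by finitely many subsets rational in both. After shrinking $G$, the automorphisms $\exp(\chi(g)\cdot\theta)$ converge on all these affinoids, and they glue.

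\begin{definition}\label{def:twist}
The \emph{twist} of $(Z,\theta)$ is the space $Z\times_X\tX$, on whose functions $g$ acts by $\exp(\chi(g)\cdot\theta)\otimes g$.
\end{definition}

This action is continuous, and the rings $\cO(Z_a)$ are Sen models for it.

Let $\mathcal D$ be the category of such pairs $(Z,\theta)$ defined over some $R_{G'}$. Its morphisms are the maps compatible with the vector fields and defined over some $R_{G''}$. Let $\mathcal C$ be the category of quasi-compact spaces over $\tX$ with a continuous semilinear action of some open subgroup. Its morphisms are the maps over $\tX$ which are equivariant for some open subgroup.

\begin{theorem}\label{thm:equiv}
The twist is an equivalence $\mathcal D\to\mathcal C$. If $Y$ is the twist of $(Z,\theta)$, then $\theta_{Y,i}$ is the base change of $\theta_i$.
\end{theorem}

\begin{proof}
The second claim holds by construction. The functor is faithful, because $Z\times_X\tX\to Z$ is surjective, and injective on functions by Lemma \ref{lem:inv}.

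Let $f\colon Y\to Y'$ be an equivariant map between the twists of $Z$ and $Z'$. Cover $Y$ by finitely many rational subsets $V$ of the affinoids $Z_a\times_X\tX$, each mapping into some $Z_b'\times_X\tX$. By Proposition \ref{prop:affinoid}(3) and Proposition \ref{prop:unique}, after shrinking $G$ each $f|_V$ descends to a map $Z_V\to Z'_b$ compatible with the vector fields. These maps glue by faithfulness. So the functor is full.

Now let $Y$ be in $\mathcal C$, and cover it by finitely many good affinoids $U_a$. By Proposition \ref{prop:affinoid}, after shrinking $G$ each $U_a$ is the twist of an affinoid $Z_a$. Each $U_a\cap U_b$ is a finite union of rational subsets of $U_a$, so it is the twist of a quasi-compact open $Z_{ab}\subseteq Z_a$. By full faithfulness we obtain isomorphisms $Z_{ab}\cong Z_{ba}$ which respect the vector fields and satisfy the cocycle condition. The glued space $Z$ has twist $Y$. It is separated, since this can be checked after the base change $\tX\to X$ \cite[Proposition 10.11]{SchD}.
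\end{proof}

\subsection{The descent criterion}

\begin{theorem}\label{thm:descent}
Let $Y$ be a space over $\tX$ with a continuous semilinear action of $G$. The following are equivalent.
\begin{enumerate}
\item There is an equivariant isomorphism $Y\cong Z\times_X\tX$, where $Z$ is a rigid space over $X$, smooth in situation (II), and $G$ acts through $\tX$.
\item All the vector fields $\theta_{Y,i}$ vanish.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). The rings of functions of small affinoids of $Z$ are Sen models with zero operators, so (2) holds. Moreover $|Z|=|Y|/G$, and $\cO_Z$ is the sheaf of $G$-invariants by Lemma \ref{lem:inv}. Thus $Z$ is canonically the quotient $Y/G$.

Assume (2). Good affinoids have finitely many translates, so $Y$ is a union of $G$-stable quasi-compact open subsets. As $Z$ is canonical, we may assume that $Y$ is quasi-compact. By Theorem \ref{thm:equiv}, statement (1) holds for an open normal subgroup $G'$, with a separated space $Z'$ over $X'=\Spa(R_{G'},R_{G'}^\circ)$. The group $\Delta=G/G'$ acts on $Z'=Y/G'$, compatibly with its free action on $X'$. By Theorem \ref{thm:CT}, the quotient $Z=Z'/\Delta$ is a rigid space with $Z\times_XX'=Z'$. In situation (II) it is smooth over $X$, since $Z'$ is smooth over $X'$.
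\end{proof}

\section{The Sen vector field}\label{sec:sen}

We now work in situation (I), and set $\Theta_Y=\theta_{Y,1}$. Theorems \ref{thm:descent} and \ref{thm:equiv} give parts (1) and (2) of Theorem \ref{A}. Functoriality gives one implication of part (3), and the following theorem gives the other.

\begin{theorem}\label{thm:complete}
Let $Y$ be a quasi-compact separated rigid space over $C$, with two continuous semilinear actions of $G$ which have the same Sen vector field $\Theta$. On some open subgroup, the two actions are conjugate by a $C$-linear automorphism of $Y$.
\end{theorem}

\begin{proof}
Write the actions as $g$ and $g^*$. Cover $Y$ by finitely many affinoids $U_a$ which are good for both. The intersections $U_a\cap U_b$ are affinoid, and they are good since their rings are topologically generated by $\cO(U_a)$ and $\cO(U_b)$. After shrinking $G$, both actions preserve the $U_a$, the first action is the twist of a pair $(Z,\theta)$ over the field $R$, and each $U_a$ comes from an affinoid of $Z$.

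Let $\fz_0$ be the Banach Lie algebra of vector fields on $Z$ commuting with $\theta$. The functor $-\hot_RC$ preserves kernels, so $\fz=\fz_0\hot_RC$ is the Lie algebra of vector fields on $Y$ commuting with $\Theta$. The first action induces the action of $G$ on $\fz$ through $C$.

The exponential maps a small ball in $\fz$ onto a group of automorphisms of $(Y,\Theta)$. On this ball, the Campbell--Hausdorff formula gives
\begin{equation}\label{eq:BCH}
\log(e^ve^w)=v+w+O(\|v\|\,\|w\|).
\end{equation}
The automorphism $c(g)=g^*g^{-1}$ is $C$-linear and commutes with $\Theta$. As $g\to1$, it tends to the identity on the generators of each $\cO(U_a\cap U_b)$, hence in operator norm. So after shrinking $G$ we have $c(g)=e^{\ell(g)}$, where $\ell\colon G\to\fz$ is continuous and as small as we wish. We have $c(gh)=c(g)\cdot g(c(h))$, and conjugating the second action by $e^v$ replaces $c(g)$ by $e^{-v}c(g)e^{g(v)}$.

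We first make $c$ trivial on $H$. Suppose that $\|\ell\|\le\varepsilon$ on $H$. Choose an open normal $H_1\subseteq H$ on which $\|\ell\|\le\varepsilon^2$, take $\alpha$ as in (T1), and put $v=\sum_ss(\alpha)\ell(s)$, the sum running over coset representatives. Then $\|v\|\le p\varepsilon$. The cocycle relation and \eqref{eq:BCH} give
\[ h(v)=v-\ell(h)+O(\varepsilon^2)\qquad(h\in H), \]
with a constant depending only on $p$ and $\fz$. So conjugating by $e^v$ replaces $\varepsilon$ by $O(\varepsilon^2)$. These conjugations converge, and we may assume that $\ell$ vanishes on $H$. It then takes values in $\fz^H=\fz_0\hot R_\infty$.

Next take $n$ large, and write $\sigma=\sigma_1$ and $P=P_1$. The element $w=\ell(\sigma)$ is as small as we wish, while $\kappa$ is fixed. Put $v=-(\sigma-1)^{-1}(1-P)w$. By \eqref{eq:BCH}, conjugating by $e^v$ replaces $w$ by
\[ Pw+O\big(\|w\|\,\|(1-P)w\|\big), \]
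with a constant depending only on $\kappa$ and $\fz$. Under iteration, $\|w\|$ stays at most $\kappa$ times its initial value, and $\|(1-P)w\|$ decreases geometrically. In the limit, $w$ lies in $\fz_0\otimes_RR_n$.

On $G_n$, the conjugated second action is now the twist of $(Z_{R_n},\theta+p^{-n}w)$. Its Sen vector field is still $\Theta$, because we conjugated by automorphisms commuting with $\Theta$. Hence $w=0$, and the two actions agree on $G_n$.
\end{proof}

\begin{example}
Let $Z$ be the closed unit disc over $K$, and $\theta=f(x)\partial_x$ for some nonzero $f\in K\langle x\rangle$. The twist is a closed disc over $C$ with an action of an open subgroup of $G_K$ which descends to no finite extension. Two such actions become isomorphic on an open subgroup exactly when the vector fields are conjugate by an automorphism of the disc over $C$.
\end{example}

\section{The Higgs field of a pro-\'etale family}\label{sec:higgs}

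In this section $X$ is an arbitrary smooth rigid space over $C$, and $\pi\colon Y\to X$ is a pro-\'etale family. The relative tangent bundles over a perfectoid cover descend to a v-vector bundle $T_{Y/X}$ on $Y$.

\subsection{Construction}
Each member of a pro-\'etale cover of $X$ is a limit of finite \'etale covers of some space \'etale over $X$ \cite[\S3]{SchR}. So $X_{\text{\'et}}$ has a basis of affinoids $X_0$ as in situation (II), such that $\tY=Y\times_X\tX_0$ is a separated smooth adic space over the universal cover $\tX_0$.

The action of $G=\pi_1(X_0)$ on $\tY$ is continuous. Indeed, $G\times\tY$ is smooth over the perfectoid space $G\times\tX_0$, so the action map is a morphism of adic spaces. If $U\subseteq\tY$ is standard \'etale over a ball, then by quasi-compactness the action maps $G'\times U$ into $U$ for some open subgroup $G'$. The functions on $G'\times U$ are the continuous maps $G'\to\cO(U)$, so $U$ is good.

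The section $\sum_i\theta_{\tY,i}\otimes\dlog T_i$ is $G$-invariant, so it descends to $Y\times_XX_0$. Since Kummer characters naturally take values in $\Z_p(1)$, it is a section of $T_{Y/X}\otimes\pi^*\Omega^1_X(-1)$.

\begin{theorem}\label{thm:higgs}
These sections glue to a section $\theta_Y$ with the properties stated in Theorem \ref{B}.
\end{theorem}

\begin{proof}
Let $f\colon X_1\to X_0$ be any map between affinoids as in situation (II), not necessarily compatible with the coordinates. Lift it to the universal covers. The pullback of a Sen model satisfies the hypothesis of Proposition \ref{prop:change}, with $u_j=f^*T_j$. So our section is compatible with pullback along $f$. This shows that it is independent of the coordinates, that it glues, and that it commutes with base change. The identity $[\theta_Y,\theta_Y]=0$ says that the $\theta_{\tY,i}$ commute, and functoriality in $Y$ was noted in Section \ref{sec:spaces}. Since $Y\times_XX_0=\tY/G$, part (2) follows from Theorem \ref{thm:equiv}, the twist being the quotient by $G$ of the space in Definition \ref{def:twist}.

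We prove (1). If $Y$ is a smooth rigid space over $X$, then $\theta_Y=0$ by Theorem \ref{thm:descent}. Conversely, assume that $\theta_Y=0$. By the same theorem, each $Y\times_XX_0$ is a smooth rigid space over $X_0$.

Let $x\in X$, and lift it to some $X_0$. After replacing $X$ and $X_0$ by neighbourhoods of these points, $X$ is a connected affinoid and $X_0$ is open in a finite \'etale cover of $X$. Choose a Galois cover $X'\to X$ dominating this one, with group $\Delta$. Then $Y\times_XX'$ is a smooth rigid space over the preimage of $X_0$, and hence over the union of its $\Delta$-translates. This union is the preimage of an open neighbourhood of $x$. By Theorem \ref{thm:CT}, $Y$ is a smooth rigid space over that neighbourhood.
\end{proof}

\subsection{Twisting by a torsor}
Let $J$ be a commutative separated smooth group over $X$, acting on a pro-\'etale family $Y$. By functoriality for the two projections, the Higgs field of $J\times_XY$ is $(0,\theta_Y)$. By functoriality for the action map, $\theta_Y$ is $J$-invariant.

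In particular, let $\cL$ be a $J$-torsor with sections on a pro-\'etale cover. Its invariant vector fields form the bundle $\Lie J$. So $\theta_\cL=\tau_\cL$ for a unique $\tau\in H^0(X,\Lie J\otimes\Omega^1_X(-1))$.

\begin{theorem}\label{thm:twist}
The functor $Z\mapsto\cL\times^JZ$ is an equivalence from separated smooth rigid $X$-spaces with a $J$-action to pro-\'etale families $Y$ with a $J$-action such that $\theta_Y=\tau_Y$.
\end{theorem}

\begin{proof}
Let $Y$ be a pro-\'etale family with a $J$-action. Then $Y'=\cL\times^JY$ is pro-\'etale locally isomorphic to $Y$, and it carries a $J$-action since $J$ is commutative. So twisting by $\cL$ is an autoequivalence of the category of such families, with inverse the twist by $\cL^{-1}$.

The invariant section $\theta_Y$ induces a section $\overline\theta_Y$ on $Y'$, which vanishes if and only if $\theta_Y$ does. Functoriality for the surjection $\cL\times_XY\to Y'$ gives
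\[ \theta_{Y'}=\tau_{Y'}+\overline\theta_Y. \]
Hence $\theta_{Y'}=\tau_{Y'}$ if and only if $\theta_Y=0$. By Theorem \ref{thm:higgs}, this holds if and only if $Y$ is a smooth rigid space over $X$. Such spaces embed fully faithfully in diamonds, which concludes the proof.
\end{proof}

\begin{example}
For a torsor under a vector group, $\tau$ is up to sign the image of its class under \eqref{eq:HT}. Suppose that $X$ is defined over $K$ and take $J=T_X(1)$. Then Faltings' extension \cite[Corollary 6.14]{SchR} provides a torsor for which $\tau$ is the identity. Theorem \ref{thm:twist} then gives a global correspondence for Higgs fields which integrate to an action of $T_X(1)$.
\end{example}

\section{An application: Spaces without vector fields}\label{sec:app}

Since the obstructions are vector fields, they often vanish for geometric reasons.

\begin{corollary}
Let $Y$ be a separated rigid space over $C$ with no nonzero vector fields. Every continuous semilinear action of $G_K$ on $Y$ comes from a model of $Y$ over $K$.
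\end{corollary}

\begin{proof}
This follows from Theorem \ref{A}(1).
\end{proof}

\begin{corollary}\label{cor:family}
Let $X$ be a smooth rigid space over $K$ or $C$, let $X^\circ\subseteq X$ be a dense Zariski open subspace, and let $Y\to X$ be a pro-\'etale family. Assume one of the following.
\begin{enumerate}
\item The fibres of $Y$ over the $C$-points of $X^\circ$ have no nonzero vector fields.
\item The restriction of $Y$ to $X^\circ$ is a smooth rigid space over $X^\circ$.
\end{enumerate}
Then $Y$ is a smooth rigid space over $X$.
\end{corollary}

\begin{proof}
We may assume that $X$ is affinoid. Suppose first that the base field is $C$. Locally, $\theta_Y$ is given by vector fields $\theta_i$ on a smooth affinoid $Z$ over some $X_0$ \'etale over $X$. Under either hypothesis, they vanish on the fibres of $Z$ over the $C$-points above $X^\circ$. The preimage of $X^\circ$ is dense in the reduced space $Z$, so $\theta_i=0$. We conclude by Theorem \ref{B}.

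If the base field is $K$, the first case shows that $Y_C$ is a separated smooth rigid space over $X_C$. Its Galois action is continuous, by the argument at the start of Section \ref{sec:higgs}. Since $\Theta_{X_C}=0$, functoriality shows that $\Theta_{Y_C}$ is a vector field over $X_C$. It vanishes by the same density argument, and we conclude by Theorem \ref{A}.
\end{proof}

Part (1) applies, for instance, to families of proper curves of genus at least two and to families of K3 surfaces, with no polarization assumed. Part (2) extends the analyticity criterion for torsors of \cite{HeuM}.

\begin{thebibliography}{ALRS26}

\bibitem[AGT16]{AGT} A.~Abbes, M.~Gros and T.~Tsuji, \emph{The $p$-adic Simpson correspondence}, Ann. of Math. Studies 193, Princeton University Press, 2016.

\bibitem[ALRS26]{ALRS} J.~Ansch\"utz, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo and P.~Scholze, \emph{Rational analytic prismatization}, arXiv:2610.27918.

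\bibitem[BC08]{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem[Bha26]{Bhatt} B.~Bhatt, \emph{Non-abelian $p$-adic Hodge theory and stacks}, arXiv:2611.13877.

\bibitem[BL93]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Formal and rigid geometry I. Rigid spaces}, Math. Ann. 295 (1993).

\bibitem[CT09]{CT09} B.~Conrad and M.~Temkin, \emph{Non-archimedean analytification of algebraic spaces}, J. Algebraic Geom. 18 (2009).

\bibitem[CT19]{CT19} B.~Conrad and M.~Temkin, \emph{Descent for non-archimedean analytic spaces}, arXiv:1912.06230.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem[Fal05]{Fal} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem[Heu22]{HeuM} B.~Heuer, \emph{Moduli spaces in $p$-adic non-abelian Hodge theory}, arXiv:2207.13819.

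\bibitem[Heu25]{HeuS} B.~Heuer, \emph{A $p$-adic Simpson correspondence for smooth proper rigid varieties}, Invent. Math. 240 (2025).

\bibitem[Heu26]{HeuT} B.~Heuer, \emph{$G$-torsors on perfectoid spaces}, \'Epijournal G\'eom. Alg\'ebrique 10 (2026), Article 2.

\bibitem[LZ17]{LZ} R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem[RC22]{RC} J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[Sch13a]{SchR} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013); corrigendum, ibid. 4 (2016).

\bibitem[Sch13b]{SchS} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013.

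\bibitem[Sch17]{SchD} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW20]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, Princeton University Press, 2020.

\bibitem[Sen80]{Sen} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980).

\bibitem[Tat67]{Tate} J.~Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields (Driebergen, 1966), Springer, 1967.

\end{thebibliography}

\end{document}
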